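\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem*{mainA}{Main Lemma A}
\newtheorem*{mainB}{Main Lemma B}

\newcommand{\partn}[1]{\smallskip\noindent\textbf{#1.}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sM}{\mathscr{M}}
\DeclareMathOperator{\Fol}{Fol}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Oscillating return probabilities]{Oscillating return probabilities\\ on finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

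\begin{abstract}
The return probability of a random walk on an amenable group can be prescribed one scale at a time, at the price of infinitely many relations.
We show that finitely many relations suffice.
Every computable number in $[50/51,1)$ is the return exponent of a finitely presented solvable group, and there is a finitely presented solvable group that has no return exponent.
More generally, we prescribe the return probability and the F{\o}lner function by means of a computable function.

As an application, we obtain a finitely presented group on which the simple random walk fails the strong ratio limit property.
The mechanism comes from the study of Gibbs measures at low temperatures: two ground states have the same energy, and their entropies take turns in being the larger.
\end{abstract}

\maketitle

\section{Introduction}
The return probability of a random walk on a finitely generated amenable group can decay in a very irregular way.
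Brieussel found groups for which it oscillates between different stretched exponentials~\cite{Bri13}, and Brieussel and Zheng realized a large class of prescribed functions~\cite{BriZhe21}.
F{\o}lner functions are just as flexible, see~\cite{BriZhe21,ErsZhe20}.
These constructions modify the group at infinitely many scales, and they do not give finite presentations.

The familiar finitely presented examples are much more regular.
The decay is polynomial for virtually nilpotent groups, and of type $\exp(-n^{1/3})$ for polycyclic groups of exponential growth and for solvable Baumslag--Solitar groups~\cite[\S15]{Woe00}.
For metabelian groups the types $\exp(-n^{k/(k+2)})$, with $k$ an integer, appear~\cite{Jac19}.
As far as we know, it was open whether the exponent in such an estimate can be irrational, or can fail to exist, for a finitely presented amenable group.
In this paper we show that both things happen.

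Our model is a construction of Coronel and Rivera-Letelier~\cite{CorRiv15}, who build on an idea of van Enter and Ruszel~\cite{vEnRus07}.
Their potential has two families of ground states with the same energy.
Two nested sequences of constraints change the entropies of these families at alternate scales, so each family is preferred at arbitrarily low temperatures, and the Gibbs measures diverge.
We follow this scheme with the number of steps of the walk in the role of the inverse temperature.
The difficulty is that the constraints for all the scales must be consequences of finitely many relations.
In~\S\ref{ss:solvable} we state the result that overcomes it, and in~\S\ref{ss:ratio} we use it to make two ground states compete.

We use the following terminology.
A probability measure $\mu$ on a group is \emph{admissible} if it is symmetric, its support is a finite generating set, and $\mu(e)>0$.
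It is \emph{lazy} if in addition $\mu(e)\ge\frac12$.
Put
$$ \kappa_\mu(n):=-\log\mu^{*n}(e). $$
The \emph{return exponent} is the limit of $\log\kappa_\mu(n)/\log n$, when it exists.
Given a finite symmetric generating set $\Sigma$, the \emph{F{\o}lner function} $\Fol(r)$ is the least cardinality of a nonempty finite set $\Omega$ such that $|\Omega g\setminus\Omega|\le|\Omega|/r$ for every $g$ in $\Sigma$.
We write $a\asymp b$ when $a/b$ is bounded above and below by positive constants.
Finally, $\N=\{1,2,\ldots\}$, and $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Finitely presented solvable groups}
\label{ss:solvable}
Fix an integer $D\ge100$ and a computable nondecreasing function $f\colon\N\to\N$ satisfying $f(r)\le r$.
Put
$$ r(n):=\min\{r\in\N : r^{D+2}f(r)\ge n\}. $$

\begin{theoalph}[Prescribed return probabilities]
\label{t:solvable}
There is a finitely presented solvable group $G$ such that, for every lazy measure $\mu$ on $G$ and all large $n$,
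$$ \kappa_\mu(n)\asymp \frac{n}{r(n)^2}. $$
Moreover, there is an integer $C$ such that for every $r$ in $\N$,
$$ \log\Fol(r)\le Cr^Df(Cr)
\quad\text{and}\quad
\log\Fol(Cr)\ge C^{-1}r^Df(r). $$
\end{theoalph}

Some restriction like computability is unavoidable, since there are only countably many finitely presented groups.
The bound $D\ge100$ is an artifact of the construction; we obtain no information about exponents below $50/51$.

\begin{coro}
\label{c:exponents}
\begin{enumerate}
\item For every computable real number $\alpha\ge100$ there is a finitely presented solvable group for which $\log\Fol(r)\asymp r^\alpha$ and $\kappa_\mu(n)\asymp n^{\alpha/(\alpha+2)}$, for every lazy $\mu$.
\item There are finitely presented solvable groups $G^+$ and $G^-$, and integers $n_k\to+\infty$, with the following property.
If $\kappa^+$ and $\kappa^-$ are defined by lazy measures on $G^+$ and $G^-$, then $\kappa^+(n_k)/\kappa^-(n_k)$ tends to $+\infty$ along even $k$ and to $0$ along odd $k$.
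Neither of these groups has a return exponent.
\end{enumerate}
\end{coro}

We derive Theorem~\ref{t:solvable} from the following algebraic statement.

\begin{mainA}
There is a finitely presented solvable group $G=N\rtimes\Z^b$, a finite symmetric generating set $\Sigma$ made of elements of $N$ and of the vectors $\pm e_1,\ldots,\pm e_b$, and an integer $C$, such that the following hold for every $r$ in $\N$.
\begin{enumerate}
\item The conjugates of the elements of $\Sigma\cap N$ by the elements of $[-r,r]^b$ generate a subgroup $N_r$ of order at most $\exp(Cr^Df(Cr))$.
\item There are $r^Df(r)$ elements of word length at most $Cr$ that form a basis of an elementary abelian $2$-group.
\end{enumerate}
\end{mainA}

The closest earlier construction is Kharlampovich's simulation of counter machines in finitely presented solvable groups~\cite{Kha81}, see also~\cite{KhaMyaSap17}.
We take from it the idea of storing configurations in an abelian normal subgroup.
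The finite presentation relies on arguments of Baumslag~\cite{Bau72} and Abels~\cite{Abe79}.
To control the word problem it is enough to follow the legitimate computations of the machine.
To control return probabilities we must count the whole subgroup, including the vectors that are not configurations, and the machine must govern its largest part.
For the first purpose we use the Frobenius map to store a stack, so that the unwanted vectors cancel modulo $2$.
For the second we enlarge the last layer of the subgroup by a tensor factor.

The proofs of Main Lemma~A, Theorem~\ref{t:solvable}, and Corollary~\ref{c:exponents} are in~\S\ref{s:solvable}.

\subsection{Ratio limits}
\label{ss:ratio}
An admissible measure $\mu$ has the \emph{strong ratio limit property} if $\mu^{*n}(x)/\mu^{*n}(e)$ converges for every $x$ in the group.
This holds on amenable groups, by a theorem of Avez~\cite{Ave73}, and on hyperbolic groups, by the local limit theorem of Gou\"ezel~\cite{Gou14}.
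Whether it always holds is recorded as an open question in~\cite{DorDusGek23,DorGekPru26}.
The analogous statement for heat kernels was conjectured by Davies~\cite{Dav97}.
Kozma disproved it for graphs, by joining two halves whose apparent dimensions alternate with the scale~\cite{Koz14}; see~\cite{Li26} for manifolds.
Kozma's graph is not transitive.
Theorem~\ref{t:solvable} lets us produce such an alternation in the Cayley graph of a finitely presented group.

\begin{theoalph}[Divergence of ratios]
\label{t:ratio}
There is a finitely presented group with a finite symmetric generating set containing $e$, such that the uniform measure on this set does not have the strong ratio limit property.
For the corresponding continuous-time walk, with distribution $h_t$ at time $t$, there is also an $x$ such that $h_t(x)/h_t(e)$ does not converge as $t\to+\infty$.
\end{theoalph}

The group is the direct product of $G^+$, $G^-$, a free product $\Z^d*\Z^d$, and a finite group.
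The free product supplies the two ground states.
The next result says that a walk conditioned to return at time $n$ prefers each of them infinitely often.

\begin{mainB}
There is a finitely presented group with an admissible measure $\mu$ taking rational values, a decomposition $\mu=\mu^++\mu^-$ into nonnegative functions, and integers $n_k\to+\infty$, with the following property.
For all large $k$ and every $n$ in $[n_k,2n_k]$, the number
$$ \theta_n:=\frac{(\mu^+*\mu^{*(n-1)})(e)}{\mu^{*n}(e)} $$
satisfies $\theta_n\le\frac13$ if $k$ is even, and $\theta_n\ge\frac23$ if $k$ is odd.
\end{mainB}

Main Lemma~B and Theorem~\ref{t:ratio} are proved in~\S\ref{s:ratio}.

\section{Finitely presented solvable groups}
\label{s:solvable}
In~\S\ref{ss:tame} we construct modules whose semidirect products are finitely presented, and in~\S\ref{ss:machine} a vector space of prescribed growth.
The two are put together in~\S\ref{ss:proof A}.

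Let $\F$ be the field with two elements.
Modules are right modules over group algebras with coefficients in $\F$, and tensor products are over $\F$.
We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$.
Put
$$ R:=\F[t,t^{-1},(1+t)^{-1}]
\quad\text{and}\quad
R^{(k)}:=R^{\otimes k}, $$
and let $Q\cong\Z^2$ be the group of units generated by $t$ and $1+t$.
We call the elements of $Q^k\subset R^{(k)}$ \emph{monomials}; they span $R^{(k)}$.
The \emph{height} of a monomial is its sup-norm in $\Z^{2k}$, and $R^{(k)}[r]$ is the span of the monomials of height at most $r$.
Clearing denominators, we see that $\dim R^{(k)}[r]\le(4r+1)^k$.

\subsection{Tame modules}
\label{ss:tame}
Say that a $\Gamma$-module $M$ is \emph{tame} if $(M\oplus M)\rtimes\Gamma$ is finitely presented.
For abelian $\Gamma$ this agrees with the notion of Bieri and Strebel~\cite{BieStr80}.
If $M$ is tame, then the retracts $\Gamma$ and $M\rtimes\Gamma$ are finitely presented, and $M$ is a finitely generated module.
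Given a homomorphism from $\Gamma$ to a group $H$, a \emph{copy of $M$ in $H$} is a homomorphism $M\to H$, not necessarily injective, that is equivariant for the action of $\Gamma$ on $H$ by conjugation.

\begin{lemm}
\label{l:tests}
Let $M$ be a tame $\Gamma$-module with a finite generating set $X$.
\begin{enumerate}
\item There is a finite set of relations in $X$ and $\Gamma$ such that a map $X\to H$ extends to a copy of $M$ if and only if it satisfies them.
\item There is a finite set $E$ of pairs of elements of $X\Gamma$ such that the images of two copies $\iota$ and $\iota'$ commute as soon as $[\iota(a),\iota'(a')]=1$ for all $(a,a')$ in $E$.
\end{enumerate}
In particular, $M^n\rtimes\Gamma$ is finitely presented for every $n$.
\end{lemm}

\begin{proof}
If a finitely generated group maps onto a finitely presented one, then every set that normally generates the kernel has a finite subset that does so.
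For part~1, apply this to the map from the free product of $\Gamma$ and the free group on $X$ onto $M\rtimes\Gamma$.
For part~2, apply it to $(M*M)\rtimes\Gamma\to(M\oplus M)\rtimes\Gamma$.
\end{proof}

\begin{lemm}
\label{l:tensor}
If $M$ is a tame $\Gamma$-module and $M'$ is a tame $\Gamma'$-module, then $M\otimes M'$ is a tame $(\Gamma\times\Gamma')$-module.
Moreover, for every $k$ the $Q^k$-module $R^{(k)}$ is tame.
\end{lemm}

\begin{proof}
Let $X$ and $X'$ be finite generating sets, and let $E'$ be given by Lemma~\ref{l:tests} for $M'$.
Let $H$ be generated by $\Gamma\times\Gamma'$ and by symbols $(x,x',\nu)$, for $x\in X$, $x'\in X'$, and $\nu\in\{1,2\}$.
Finitely many relations ensure that $x\mapsto(x,x',\nu)$ extends to a copy $\iota_{x',\nu}$ of $M$, and that $x'\mapsto(x,x',\nu)$ extends to a copy $\iota'_{x,\nu}$ of $M'$.
A conjugate of a copy of $M$ by an element of $\Gamma'$ is again a copy of $M$, and symmetrically.
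So finitely many further relations ensure that $(\iota_{x',\nu})^{g'}$ commutes with $(\iota_{y',\nu'})^{h'}$, for every pair $(x'g',y'h')$ in $E'$ and all $\nu,\nu'$.

For $g$ and $h$ in $\Gamma$, the copies $(\iota'_{x,\nu})^g$ and $(\iota'_{y,\nu'})^h$ of $M'$ now commute on the pairs in $E'$, and therefore they commute.
Thus the normal closure of the symbols is abelian.
As a module it satisfies the relations of $M$ in the first variable and those of $M'$ in the second, so it is a quotient of $(M\otimes M')^2$.
All the relations we imposed hold in $(M\otimes M')^2\rtimes(\Gamma\times\Gamma')$, so $H$ is isomorphic to this group.

It remains to show that $R$ is tame, for which we recall the argument of~\cite{Bau72}.
Take generators $a_1,a_2,t,s$ and, for all $i$ and $j$, the relations
$$ [t,s]=a_i^2=[a_i,a_j]=[a_i,a_j^t]=1
\quad\text{and}\quad
a_i^s=a_ia_i^t. $$
Suppose that $n\ge1$ and that $[a_i,a_j^{t^m}]=1$ for all $i,j$ and $|m|\le n$.
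Conjugating the case $m=n$ by $s$ shows that $a_ia_i^t$ commutes with $a_j^{t^n}a_j^{t^{n+1}}$, and hence that $a_i$ commutes with $a_j^{t^{n+1}}$.
By induction the $a_i^{t^m}$ generate an abelian group.
Conjugation by $s$ maps it into itself, so the normal closure of $a_1$ and $a_2$ is abelian too.
It follows that the presented group is $R^2\rtimes Q$.
\end{proof}

Given $\ell\ge1$, put $S:=R\otimes R^{(\ell)}$, and regard $R$ and $R^{(\ell)}$ as subrings of $S$.
Let $B_\ell$ be the solvable group of matrices
$$ \begin{pmatrix} q_1&a&s\\ 0&q_2&s'\\ 0&0&q_3\end{pmatrix},
\qquad q_1,q_2\in Q\subset R,\quad q_3\in Q^\ell\subset R^{(\ell)},\quad a\in R,\quad s,s'\in S. $$
It acts on the space of row vectors $V_\ell:=R\oplus R\oplus S$, which is generated as a module by $(1,0,0)$.

\begin{prop}
\label{p:Abels}
The $B_\ell$-module $V_\ell$ is tame.
\end{prop}

\begin{proof}
Put $H:=(V_\ell\oplus V_\ell)\rtimes B_\ell$, and let $\Delta$ be the diagonal subgroup of $B_\ell$.
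For $\nu$ in $\{1,2\}$, let $x_\nu,u_\nu\colon R\to H$ and $c_\nu\colon S\to H$ be the three coordinates of the $\nu$-th summand.
Let $y\colon R\to H$ and $z,w\colon S\to H$ be the elementary matrices in the positions $(1,2)$, $(2,3)$, and $(1,3)$.
Conjugation by $\diag(q_1,q_2,q_3)$ multiplies the arguments of $x_\nu$, $u_\nu$, $c_\nu$, $y$, $z$, and $w$ by
\begin{equation}
\label{e:weights}
q_1,\quad q_2,\quad q_3,\quad q_1^{-1}q_2,\quad q_2^{-1}q_3,\quad\text{and}\quad q_1^{-1}q_3.
\end{equation}
In part~1 we define a finitely presented group $\widetilde H$ mapping onto $H$, and in part~2 we show that the map is injective.

\partn{1}
The group $\widetilde H$ is generated by $\Delta$ and seven further elements, and all of its relations hold in $H$.
Each of the seven subgroups $x_\nu,u_\nu,y,z,w$ of $H$ is the tame module $R$ or $S$, on which $\Delta$ acts through a split surjection onto $Q$ or $Q^{1+\ell}$.
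By Lemma~\ref{l:tests}, finitely many relations give $\Delta$-equivariant homomorphisms from $R$ or $S$ to $\widetilde H$, which we denote by the same letters.
We claim that finitely many more relations imply
\begin{equation}
\label{e:Steinberg}
[x_\nu(a),y(a')]=u_\nu(aa')
\quad\text{and}\quad
[y(a),z(s)]=w(as),
\end{equation}
and imply that all the other pairs among these seven subgroups commute, except for the pairs $(x_\nu,w)$ and $(u_\nu,z)$.

For $(x_1,x_2)$ and $(u_1,u_2)$, use that $R$ is tame.
For $(z,w)$, use that $R^{(\ell)}$ is tame to make $z(R^{(\ell)})$ commute with $w(R^{(\ell)})$, and conjugate by the matrices $\diag(q_1,q_2,1)$.
The remaining pairs are
$$ (x_\nu,u_{\nu'}),\ (x_\nu,y),\ (x_\nu,z),\ (u_\nu,y),\ (u_\nu,w),\ (y,z),\ (y,w). $$
For each of them, \eqref{e:weights} shows that $\Delta$ acts transitively on pairs of monomial arguments, so one relation gives the required identity for all monomials.
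Commutation extends to sums of monomials.
So does~\eqref{e:Steinberg}, because in each case the right-hand side commutes with both subgroups on the left.
This proves the claim.

\partn{2}
Consider the following elements of $\widetilde H$, all of order at most $2$:
$$ x=x_\nu(a),\quad y=y(a'),\quad z=z(s),\quad u=u_\nu(aa'),\quad w=w(a's). $$
Since $x$ commutes with $z$, the element $x^y=xu$ commutes with $z^y=zw$.
Using the commutation relations of part~1, the identity $xuzw=zwxu$ becomes $uzxw=zuwx$, that is, $[u,z]=[w,x]$.
Define $c_\nu(s):=[u_\nu(1),z(s)]$.
Taking $a=1$ and $a'=1$ in turn, we obtain
\begin{equation}
\label{e:corner}
[u_\nu(a),z(s)]=[w(s),x_\nu(a)]=c_\nu(as).
\end{equation}
The first expression shows that $c_\nu(S)$ commutes with the subgroups $x_1,x_2,w$, and the second that it commutes with $u_1,u_2,z$.
It also commutes with the subgroup $y$, since $[u,z]^y=[u,zw]=[u,z]$.
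Hence $c_\nu$ is additive, and by~\eqref{e:corner} it is $\Delta$-equivariant.

These relations allow us to write every element of $\widetilde H$ as an element of $\Delta$ times a product of one value of each of the nine maps $y,z,w,x_\nu,u_\nu,c_\nu$, in a fixed order.
In $H$ such an expression is unique, so $\widetilde H\to H$ is injective.
\end{proof}

\subsection{A linear stack machine}
\label{ss:machine}
Let $J$ be a finite set, and let $\sR$ be a finite set of pairs $(\xi,I)$, where $\xi$ is in $\F^J\otimes R^{(10)}$ and $I$ is a subset of the ten variables.
Denote by $Z(\sR)$ the quotient of $\F^J\otimes R^{(10)}$ by the span of the vectors $\xi q$, where $(\xi,I)$ is in $\sR$ and $q$ is a monomial in the variables of $I$.
In general this is only a vector space.

\begin{prop}
\label{p:machine}
There are $J$, $\sR$, and an integer $C$ such that the following hold for every $r$ in $\N$.
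The image of $\F^J\otimes R^{(10)}[r]$ in $Z(\sR)$ has dimension at most $32f(Cr)$.
Moreover, there are $f(r)$ vectors $j\otimes q$, with $j$ in $J$ and $q$ a monomial of height at most $16r$, that are linearly independent in $Z(\sR)$.
\end{prop}

Before the proof, we explain how $R$ stores a stack of bits.
For a binary word $u=u_0\cdots u_{m-1}$, whose first bit is the top of the stack, define a linear map of $R$ by
$$ [u]g:=t^{u_0+2u_1+\cdots+2^{m-1}u_{m-1}}\,g(t^{2^m}). $$
It is well defined because $1+t^2=(1+t)^2$, and it satisfies $[uv]g=[u]([v]g)$.
The three \emph{tails}
$$ \alpha_0:=1,\quad \alpha_1:=t^{-1},\quad\text{and}\quad \alpha_*:=(1+t)^{-1} $$
satisfy
\begin{equation}
\label{e:tails}
\alpha_0=[0]\alpha_0,\quad \alpha_1=[1]\alpha_1,\quad\text{and}\quad \alpha_*=[0]\alpha_*+[1]\alpha_*.
\end{equation}
If $2^m>2r$, then
\begin{equation}
\label{e:span}
R[r]\subset\operatorname{span}\{[u]\alpha : |u|=m\text{ and }\alpha\text{ is a tail}\}.
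\end{equation}
Indeed, a monomial of height at most $r$ is a polynomial of degree less than $3\cdot2^m$ divided by $(t(1+t))^{2^m}$, and the tails span the polynomials of degree at most $2$ divided by $t(1+t)$.

\begin{proof}[Proof of Proposition~\ref{p:machine}]
In part~1 we show that $Z(\sR)$ can be the space of configurations of any machine with five stacks, modulo its rules.
We choose the machine in part~2, and we prove the two estimates in parts~3 and~4.

\partn{1}
Let $K$ be a finite set of states.
For a $5$-tuple $u$ of binary words, let $[u]$ act on $R^{(5)}$ factor by factor.
A \emph{rule} is a family of vectors of one of the forms
$$ k\otimes[u]g+k'\otimes[u']g
\quad\text{or}\quad
k\otimes[u]g, $$
where $k,k',u,u'$ are fixed and $g$ runs through $R^{(5)}$.
Given finitely many rules, let $Z$ be the quotient of $\F^K\otimes R^{(5)}$ by their span.

Let $m_0$ bound the lengths of the words in the rules, put $J:=K\times\{0,\ldots,m_0\}^5$, and call the ten variables $t_1,\ldots,t_5,s_1,\ldots,s_5$.
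Write $|u|$ for the tuple of lengths of $u$.
Let $\sR$ consist of the following:
\begin{itemize}
\item the vectors $(k,m)\otimes(s_i+t_i^{2^{m_i}})$, with $I$ the set of all variables;
\item the vectors $(k,m)\otimes1+(k,0)\otimes1$, with $I=\{t_1,\ldots,t_5\}$;
\item for each rule, the vector $(k,|u|)\otimes[u]1+(k',|u'|)\otimes[u']1$, or its first term alone for a rule of the second form, written in the $t_i$ and with $I=\{s_1,\ldots,s_5\}$.
\end{itemize}
The first family eliminates the $s_i$, the second identifies $(k,m)$ with $k$, and the third then gives exactly the rules.
Thus $Z(\sR)=Z$, and the image of $\F^J\otimes R^{(10)}[r]$ is contained in that of $\F^K\otimes R^{(5)}[(2^{m_0}+1)r]$.

\partn{2}
Take an alphabet of four \emph{letters}, and an extra symbol $\#$.
Since $f$ is computable and nondecreasing, and $f(4^j)\le4^j$, there is a decidable set $\sK$ of words in the four letters having exactly $f(4^j)$ words of length at most $j$, for every $j\ge0$.

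We read the stacks in blocks of four bits.
The symbol represented by a block depends only on its first three bits.
Four triples other than $000$ and $111$ represent the letters, and all the other triples represent $\#$.
For each symbol fix one block representing it, its \emph{code}.
A \emph{move} removes the top block of each of the five stacks.
Then, depending only on the state and on the five symbols read, it either changes the state and pushes the code of a word on each stack, or it \emph{kills} the configuration.
Moves are expressed by finitely many rules, of the second form in the killing case.
When we do not mention a stack, the move pushes back the code of the symbol it read there.
The \emph{content} of a stack is the word of letters above its first $\#$.

The stacks are the left and right input stacks, two work stacks, and a clock.
Let $\sM$ be a deterministic machine with a two-way read-only input and two work stacks, which halts on the input $w$ if and only if $w\notin\sK$.
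It starts with $w$ as the content of the right stack, and with $\#$ on top of the left and work stacks.
In every state it can alter the input stacks only by transferring a letter from one to the other.
It never removes a $\#$, and it does not use the clock.
Let $K$ consist of the states of $\sM$ and four new states $\mathsf a_0,\mathsf a_1,\mathsf b_0,\mathsf b_1$, with the following moves.
\begin{itemize}
\item In a halting state of $\sM$, kill.
In any other state of $\sM$, if the clock shows a letter, delete it and make one step of $\sM$; otherwise go to $\mathsf a_0$.
\item In $\mathsf a_0$, if the right stack shows a letter, transfer it to the left one; otherwise go to $\mathsf a_1$.
\item In $\mathsf a_1$, push $\#$ on the right stack and go to $\mathsf b_0$.
\item In $\mathsf b_0$, if the left stack shows a letter, transfer it to the right one; otherwise go to $\mathsf b_1$.
\item In $\mathsf b_1$, push $\#$ on the left and work stacks, and go to the initial state of $\sM$.
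\end{itemize}
We add the following \emph{erasing rules}, which do not change the state.
In $\mathsf a_1$, the top bit of the right stack may be deleted.
In $\mathsf b_1$, the top bit of any stack other than the right one may be deleted.

The \emph{datum} of a configuration is the reversed content of the left stack followed by the content of the right stack, except that we ignore the right stack in $\mathsf a_1$ and the left stack in $\mathsf b_1$.
The erasing rules, and the moves that do not kill, preserve the datum.

\partn{3}
Consider the vectors $k\otimes[u](\beta_1\otimes\cdots\otimes\beta_5)$, where each word of $u$ has $L$ blocks and each $\beta_i$ is a tail.
We show that they span a subspace of $Z$ of dimension at most $32f(16^L)$.
By part~1 and~\eqref{e:span}, this gives the first assertion.

Observe first that a configuration in which some stack is the bare tail $\alpha_*$ is zero in $Z$.
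Indeed, by~\eqref{e:tails} we can write this stack as the sum of $[b]\alpha_*$ over the sixteen blocks $b$, and we can expand any other bare tail likewise.
Two blocks that differ only in the last bit give the same result after one move, so the terms cancel in pairs.
The tails $\alpha_0$ and $\alpha_1$ read as infinite sequences of $\#$.
For a stack with tail $\alpha_*$, we let the content stop at the tail if there is no $\#$ above it.

Start from one of our vectors, whose datum $w$ has length at most $2L$, and follow the moves.
If we kill, or expose a tail $\alpha_*$, then the vector is zero; assume this does not happen.
Each step of $\sM$ shortens the content of the clock, and each transfer shortens the content of the stack being emptied.
So we reach the state $\mathsf a_1$.
Erase the right stack down to its tail, and follow the moves until $\mathsf b_1$.
The right stack now consists of the code of $w\#\#$ over a tail.
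Erase the other four stacks down to their tails.
The resulting vector is determined by $w$ and the five tails, and it is zero unless they are all in $\{\alpha_0,\alpha_1\}$.

It is also zero if $w\notin\sK$.
To see this, use the erasing rules backwards to put more letters on the clock than the running time of $\sM$ on $w$; the moves then lead to a halting state.
This leaves at most $2^5f(4^{2L})$ nonzero vectors, as claimed.

\partn{4}
The space $R$ is the direct sum of $\F[t]$ and of the rational functions in $R$ of negative degree.
Both summands are invariant by $[0]$ and $[1]$, so the projection onto $\F[t]$ commutes with every $[u]$.
Therefore, to define a linear functional on $Z$ it is enough to assign values to the vectors $k\otimes t_1^{a_1}\cdots t_5^{a_5}$, with all $a_i\ge0$, in a way that respects the rules among such vectors.
These are the configurations all of whose tails are $\alpha_0$.

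Call such a configuration \emph{doomed} if its state belongs to $\sM$ and the successive moves kill it before reaching $\mathsf a_0$.
For $w$ in $\sK$, let $\lambda_w$ be equal to $1$ on the configurations with datum $w$ that are not doomed, and to $0$ on the others.
It vanishes on the configurations that are killed.
Every other rule preserves the datum, and only the move out of $\mathsf b_1$ could change the property of being doomed.
But this move starts $\sM$ correctly on the datum, and $\sM$ does not halt on $w$.
So $\lambda_w$ is a functional on $Z$.

Every word $w$ in $\sK$ of length at most $2L$ is the datum of a configuration in the state $\mathsf a_0$ with at most $L$ blocks on each stack, so with all $a_i<16^L$.
The functionals $\lambda_w$ show that these $f(16^L)$ configurations are linearly independent.
Taking the least $L\ge0$ such that $16^L\ge r$ gives the second assertion.
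\end{proof}

\subsection{Proofs of Main Lemma A and Theorem~\ref{t:solvable}}
\label{ss:proof A}

\begin{proof}[Proof of Main Lemma A]
Let $J$ and $\sR$ be given by Proposition~\ref{p:machine}, and choose integers $\ell_1,\ldots,\ell_{10}\ge10$ whose sum is $D$.
Put
$$ \Gamma:=B_{\ell_1}\times\cdots\times B_{\ell_{10}}
\quad\text{and}\quad
T_0:=\F^J\otimes V_{\ell_1}\otimes\cdots\otimes V_{\ell_{10}}. $$
For $(\xi,I)$ in $\sR$, let $\xi_I$ be the image of $\xi$ in $T_0$ obtained by mapping the $i$-th factor $R$ into $V_{\ell_i}$ by $a\mapsto(a,0,0)$ if the $i$-th variable is in $I$, and by $a\mapsto(0,0,a)$ otherwise.
Let $T$ be the quotient of $T_0$ by the submodule generated by the $\xi_I$, and put $G:=T\rtimes\Gamma$.
By Proposition~\ref{p:Abels} and Lemmas~\ref{l:tests} and~\ref{l:tensor}, the solvable group $T_0\rtimes\Gamma$ is finitely presented.
So $G$ is finitely presented too.

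Let $\Z^b$ be the diagonal subgroup of $\Gamma$, and let $N$ be generated by $T$ and the unipotent matrices.
Let $\Sigma$ consist of the $\pm e_i$, the elementary matrices with entry $1$ in each factor of $\Gamma$, and the images in $T$ of the vectors $v_j:=j\otimes(1,0,0)^{\otimes10}$, for $j$ in $J$.

\partn{1}
Call the tensor product of $\F^J$ with the third coordinates of all the $V_{\ell_i}$ the \emph{top} of $T_0$.
It is equal to $\F^J\otimes R^{(10)}\otimes R^{(D)}$.
We claim that its image in $T$ is $Z(\sR)\otimes R^{(D)}$.

The linear span of $B_\ell$ contains the matrix unit $E_{33}$: for a variable $t'$ of $R^{(\ell)}$, multiply $\diag(1,1,1+t')+\diag(1,1,1)$ by $\diag(1,1,1/t')$.
Hence the group algebra of $\Gamma$ contains an element acting as the projection onto the top, and the intersection of a submodule with the top is equal to its projection.
In the span of $B_\ell$, the entry $(1,3)$ runs through $S$, and the entry $(3,3)$ runs through $R^{(\ell)}$.
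So the projection of the submodule generated by $\xi_I$ is spanned by the vectors $\xi q\otimes g$, with $q$ a monomial in the variables of $I$ and $g$ in $R^{(D)}$.
This proves the claim.

\partn{2}
Write $S[r]$ for $R^{(1+\ell)}[r]$.
In $B_\ell$, the unipotent matrices with $a\in R[r]$, $s'\in S[r]$, and $s\in S[2r]$ form a finite group, which preserves
$$ V_\ell[r]:=R[r]\oplus R[2r]\oplus S[3r]. $$
The product of these ten groups, together with the image in $T$ of $\F^J\otimes\bigotimes_iV_{\ell_i}[r]$, generates a finite subgroup $\widehat N_r$ of $N$.
By~\eqref{e:weights} we have $N_r\subset\widehat N_{2r}$.

The unipotent matrices contribute at most $Cr^D$ to $\log|\widehat N_r|$.
Every summand of $\F^J\otimes\bigotimes_iV_{\ell_i}[r]$ other than the top one lacks some factor $R^{(\ell_i)}$, so its dimension is at most $Cr^{10+D-\ell_i}\le Cr^D$.
By part~1 and Proposition~\ref{p:machine}, the image in $T$ of the top summand has dimension at most $Cr^Df(Cr)$.
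This proves the first property.

\partn{3}
Take the tensor products of the $f(r)$ independent vectors of Proposition~\ref{p:machine} with the $r^D$ products of powers of the variables of $R^{(D)}$ with exponents in $\{0,\ldots,r-1\}$.
By part~1, these are $r^Df(r)$ independent elements of $T$.
Each of them has the form
$$ j\otimes\bigotimes_i(0,0,q_i)=v_j\prod_i(g_i-1), $$
where $q_i$ is a monomial of height at most $16r$, and $g_i$ is the elementary matrix of $B_{\ell_i}$ with entry $q_i$ in the position $(1,3)$.
By~\eqref{e:weights}, $g_i$ has word length at most $Cr$.
The right-hand side is a product of $2^{10}$ conjugates of $v_j$ by products of distinct $g_i$'s, so it also has word length at most $Cr$.
This proves the second property.
\end{proof}

The passage from Main Lemma~A to Theorem~\ref{t:solvable} uses standard tools; for the use of cubes, compare~\cite{Ers03,ErsZhe20}.

\begin{proof}[Proof of Theorem~\ref{t:solvable}]
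Let $G$ be given by Main Lemma~A, and let $\mu$ be a lazy measure on it.
Denote by $\varrho_g$ the right translation by $g$ on $\ell^2(G)$, and put $P:=\sum_g\mu(g)\varrho_g$.
Then $0\le P\le1$, and
$$ \sE(\psi):=\langle(1-P)\psi,\psi\rangle\asymp\sum_{g\in\Sigma}\|\psi-\varrho_g\psi\|^2. $$
A change of generating set only affects the constant in the assertion about $\Fol$.

\partn{1}
Put $\Omega_r:=\{\nu a:\nu\in N_r,\ a\in[-r,r]^b\}$, so $\log|\Omega_r|\le Cr^Df(Cr)$.
Right multiplication by an element $g$ of $\Sigma\cap N$ preserves $\Omega_r$ and the coordinate $a$, because $\nu ag=\nu(aga^{-1})a$.
Each $\pm e_i$ moves a fraction at most $1/r$ of $\Omega_r$ out of it.
This gives the upper bound for $\Fol$.

Let $\psi(\nu a):=r+1-\|a\|_\infty$ on $\Omega_r$, and $\psi:=0$ elsewhere.
Then $\sE(\psi)\le Cr^{-2}\|\psi\|^2$.
Since $P^n\ge0$, we have $\mu^{*n}(g)\le\mu^{*n}(e)$ for all $g$.
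By the inequalities of Jensen and Cauchy--Schwarz, for large $r$,
$$ (1-Cr^{-2})^n\|\psi\|^2\le\langle P^n\psi,\psi\rangle\le\mu^{*n}(e)\,|\Omega_r|\,\|\psi\|^2. $$
Thus $\kappa_\mu(n)\le Cn/r^2+Cr^Df(Cr)$.
Take $r$ to be the largest integer with $Cr\le r(n)-1$.
Since $(r(n)-1)^{D+2}f(r(n)-1)<n$, we obtain $\kappa_\mu(n)\le Cn/r(n)^2$ for large $n$.

\partn{2}
Put $M:=r^Df(r)$, and let $z_1,\ldots,z_M$ be the elements of length at most $Cr$ given by Main Lemma~A.
Suppose that $|\Omega g\setminus\Omega|\le|\Omega|/(2Cr)$ for every $g$ in $\Sigma$.
Then $|\Omega z_i\setminus\Omega|\le|\Omega|/2$ for every $i$, so the graph on $\Omega$ with edges $\{g,gz_i\}$ has average degree at least $M/2$.
It is a disjoint union of subgraphs of the $M$-dimensional cube.
By the edge-isoperimetric inequality, a subgraph of a cube with average degree $\delta$ has at least $2^\delta$ vertices.
So $|\Omega|\ge2^{M/2}$, which is the lower bound for $\Fol$.

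Put $A:=M^{-1}\sum_i\varrho_{z_i}$.
By the triangle inequality there is a constant $C_0$ such that $1-A\le C_0r^2(1-P)$.
Put $\varepsilon:=1/(4C_0r^2)$.
Let $\Pi$ be the spectral projection of $1-P$ for $[0,\varepsilon]$, and $\Pi'$ that of $1-A$ for $[0,\frac12)$.
The range of $\Pi$ meets the kernel of $\Pi'$ only at $0$.
Both projections commute with left translations, so the canonical trace $\tau(X):=\langle X\delta_e,\delta_e\rangle$ of the group von Neumann algebra satisfies $\tau(\Pi)\le\tau(\Pi')$.
The spectral distribution of $A$ with respect to $\tau$ is the law of the mean of $M$ independent random signs.
By Hoeffding's inequality, $\tau(\Pi')\le e^{-M/8}$.
Therefore
$$ \mu^{*n}(e)=\tau(P^n)\le e^{-n\varepsilon}+e^{-M/8}. $$
For $r=r(n)$ we have $M\ge n/r(n)^2$, so $\kappa_\mu(n)\ge cn/r(n)^2$ for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:exponents}]
For part~1, take $D=\lfloor\alpha\rfloor$, and a computable nondecreasing $f$ with $f(r)\le r$ and $f(r)\asymp r^{\alpha-D}$.
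Then $r(n)\asymp n^{1/(\alpha+2)}$.

For part~2, take $D=100$, and put $a_k:=2^{2^k}$ and $n_k:=a_k^{103}$.
Let $f^+(r)$ be the largest $a_k\le r$ with $k$ even, and let $f^-(r)$ be the largest $a_k\le r$ with $k$ odd; in either case, use the value $1$ if there is no such $a_k$.
Let $G^\pm$ be the corresponding groups.
On $[a_k,a_{k+1})$, one of the two functions is equal to $a_k$ and the other to $a_k^{1/2}$.
For the first one we have $r(n_k)=a_k$, and for the second $r(n_k)\asymp a_k^{1+1/204}$.
Thus, for even $k$,
$$ \kappa^+(n_k)\asymp a_k^{101}
\quad\text{and}\quad
\kappa^-(n_k)\asymp a_k^{101-1/102}, $$
and for odd $k$ the same holds with the signs exchanged.
Both assertions follow.
\end{proof}

\section{Ratio limits}
\label{s:ratio}
We describe the two ground states in~\S\ref{ss:ground states}.
In~\S\ref{ss:proof B} we attach one of the groups $G^\pm$ to each of them, and let the return probabilities of these groups decide between the two.

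\subsection{Two ground states}
\label{ss:ground states}
Put $\Lambda:=\Z^d*\Z^d$ and $m:=2d+1$, and label the two factors by $+$ and $-$.
For each factor take $m$ letters of the corresponding \emph{type}, representing $0,\pm e_1,\ldots,\pm e_d$.
Let $W_n(j)$ be the number of words of length $n$ that represent the identity of $\Lambda$ and have exactly $j$ letters of type $+$.
Clearly $W_n(j)=W_n(n-j)$.

The next lemma says that, up to a polynomial factor, the closed paths that use almost only one type of letter are as numerous as all closed paths.
This is a form of the spectral degeneracy discovered by Cartwright~\cite{Car88}, see also~\cite{CanGil12}.
The bound on the norm in part~1 of the proof is also classical, see for example~\cite{Leh01}.
We give a direct proof of the statement we need.

\begin{lemm}
\label{l:two wells}
For every $\varepsilon>0$ there are $d$, $\rho>0$, and $c>0$ such that for all large $n$,
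$$ \sum_jW_n(j)\le\rho^n
\quad\text{and}\quad
\sum_{j\le\varepsilon n}W_n(j)\ge cn^{-d/2}\rho^n. $$
\end{lemm}

\begin{proof}
Consider the walk on $\Z^d$ whose steps are uniform on the $m$ letters.
Let $p_n$ be its return probability at time $n$, and $\ell\ge1$ its first return time.
Put
$$ \pi:=\operatorname{Prob}(\ell<\infty)
\quad\text{and}\quad
\eta:=\sum_{n\ge1}n\operatorname{Prob}(\ell=n). $$
We have $p_n\le1/m$ for $n\ge1$.
For $d\ge5$, sending $e_i$ to $e_{i\bmod5}$ gives a symmetric walk on $\Z^5$ in which each of the ten unit steps has probability at least $1/20$.
By Fourier inversion, $p_n\le Cn^{-5/2}$ uniformly in $d$.
So $\eta\le\sum_nnp_n$ tends to $0$ as $d\to+\infty$.
Fix $d$ such that $\eta<1$ and $\eta/(1-\eta)<\varepsilon$, and put $\rho:=m(1+\pi)$.

\partn{1}
Let $A$ be the sum of the translations by the $m$ letters on $\ell^2(\Z^d)$.
The Green function of the walk at the origin is $1/(1-\pi)$, so the Cauchy--Schwarz inequality gives
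$$ \langle A\psi,\psi\rangle\le m\|\psi\|^2-m(1-\pi)|\psi(0)|^2. $$
Apply this on each left coset of each factor of $\Lambda$, taking as origin the shortest element of the coset, and add the results.
Every element of $\Lambda$ lies in two cosets, and it is the origin of at least one of them.
So the quadratic form of the sum of the translations by all $2m$ letters is bounded by $2m-m(1-\pi)=\rho$.
As this operator has nonnegative entries, its norm is at most $\rho$.
This gives the first inequality.

\partn{2}
Put $\vartheta:=\pi/(1+\pi)$.
Define random \emph{excursions} of each type recursively, as follows.
Run the walk in the factor of the given type, conditioned on $\ell<\infty$, until time $\ell$.
At each of the $\ell-1$ intermediate positions insert $i$ independent excursions of the other type, where $i\ge0$ has probability $(1-\vartheta)\vartheta^i$.
The mean number of excursions inserted is $(\eta/\pi-1)\pi\le\eta<1$.
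So the procedure ends almost surely, and the mean length of an excursion is at most $\eta/(\pi(1-\eta))$.

By the normal form in $\Lambda$, an excursion represents the identity and none of its proper nonempty prefixes does.
It follows that the word determines all the choices that produced it.
An excursion of length $n$ has probability $\rho^{1-n}/(m\pi)$.
Indeed, by induction, if the inserted excursions have lengths $n_1,n_2,\ldots$, then its probability is
$$ \frac{m^{-\ell}}{\pi}(1-\vartheta)^{\ell-1}\prod_i\frac{\vartheta\rho^{1-n_i}}{m\pi}
=\frac{m^{-\ell}}{\pi}\Big(\frac m\rho\Big)^{\ell-1}\prod_i\rho^{-n_i}
=\frac{\rho^{1-n}}{m\pi}. $$

Now concatenate independent \emph{pieces}.
Each is a uniformly chosen letter of type $-$ with probability $1-\vartheta$, and an excursion of type $+$ with probability $\vartheta$.
A given piece of length $n$ has probability $\rho^{-n}$, and a word has at most one decomposition into pieces.

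By the renewal theorem, the probability that a piece ends exactly at time $n$ has a positive limit.
By the law of large numbers, the fraction of time spent in excursions converges almost surely to a number not exceeding $\eta/(1-\eta)<\varepsilon$.
Given the excursions and their positions, the remaining letters are independent and uniform, so they add up to $0$ with probability at least $cn^{-d/2}$.
Hence, with probability at least $cn^{-d/2}$, a piece ends at time $n$ and the word obtained represents the identity and has at most $\varepsilon n$ letters of type $+$.
Each such word accounts for probability $\rho^{-n}$, which gives the second inequality.
\end{proof}

\subsection{Proofs of Main Lemma B and Theorem~\ref{t:ratio}}
\label{ss:proof B}

\begin{proof}[Proof of Main Lemma B]
Let $G^\pm$ and $n_k$ be as in the proof of Corollary~\ref{c:exponents}.
Fix lazy measures $\lambda^\pm$ on $G^\pm$ with rational values, and let $\kappa^\pm$ be the corresponding functions.
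They are nondecreasing and subadditive, and they grow faster than $\log n$.
For every $a$ in $\N$ we have $r(a^{102}n)\le a\,r(n)$, so Theorem~\ref{t:solvable} gives $\kappa^\pm(a^{102}n)\ge ca^{100}\kappa^\pm(n)$ for large $n$, with $c$ independent of $a$.
Hence there is $\varepsilon>0$ such that for large $n$,
\begin{equation}
\label{e:increments}
\kappa^\pm(j)\le\tfrac18\kappa^\pm(n)\ \text{ if }j\le\varepsilon n,
\quad\text{and}\quad
\kappa^\pm(j)\ge\tfrac14\kappa^\pm(n)\ \text{ if }j\ge\tfrac n4.
\end{equation}
Let $d$ be given by Lemma~\ref{l:two wells} for this $\varepsilon$, and let $\nu^\pm$ be the measure on $\Lambda$ that is uniform on the letters of type $\pm$.
On the finitely presented group $G^+\times G^-\times\Lambda$, put
$$ \mu^+:=\tfrac12\,\lambda^+\otimes\delta_e\otimes\nu^+,
\quad
\mu^-:=\tfrac12\,\delta_e\otimes\lambda^-\otimes\nu^-,
\quad\text{and}\quad
\mu:=\mu^++\mu^-. $$
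This measure is admissible and takes rational values.
Sorting the paths by their number $j$ of steps of type $+$, we obtain
$$ \mu^{*n}(e)=(2m)^{-n}\sum_{j=0}^nW_n(j)\exp\big(-\kappa^+(j)-\kappa^-(n-j)\big). $$
The number $\theta_n$ is the probability that the first step is of type $+$, given that the walk returns at time $n$.
Closed paths can be permuted cyclically, so $\theta_n$ is the mean of $j/n$ with respect to the terms of this sum.

By Lemma~\ref{l:two wells} and~\eqref{e:increments}, the terms with $j\ge n/4$ add up to at most $\rho^n\exp(-\kappa^+(n)/4)$, and those with $j\le\varepsilon n$ add up to at least
$$ cn^{-d/2}\rho^n\exp\big(-\kappa^+(n)/8-\kappa^-(n)\big). $$
Therefore
$$ \theta_n\le\tfrac14+Cn^{d/2}\exp\big(-\kappa^+(n)/8+\kappa^-(n)\big). $$
For $n$ in $[n_k,2n_k]$ we have $\kappa^\pm(n_k)\le\kappa^\pm(n)\le2\kappa^\pm(n_k)$.
So, by Corollary~\ref{c:exponents}, the last term tends to $0$ uniformly on these intervals as $k\to+\infty$ along even integers.
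For odd $k$, exchange the signs and replace $\theta_n$ by $1-\theta_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ratio}]
Let $\mu$ be given by Main Lemma~B, and denote its group by $H$.
We have
$$ \theta_{n+1}=\frac{\sum_x\mu^+(x^{-1})\,\mu^{*n}(x)/\mu^{*n}(e)}{\sum_x\mu(x^{-1})\,\mu^{*n}(x)/\mu^{*n}(e)}. $$
The sums are finite and the denominator is at least $\mu(e)$.
Since $\theta_n$ diverges, so does $\mu^{*n}(x)/\mu^{*n}(e)$ for some $x$.

In continuous time we have $h_t=e^{-t}\sum_nt^n\mu^{*n}/n!$.
The quotient $(\mu^+*h_t)(e)/(\mu*h_t)(e)$ is the mean of $\theta_{n+1}$ with respect to the weights $t^n\mu^{*(n+1)}(e)/n!$.
By supermultiplicativity there is $\sigma>0$ such that $\mu^{*n}(e)\le\sigma^n$ and $\mu^{*n}(e)=\sigma^ne^{o(n)}$.
Take $t=3n_k/(2\sigma)$.
The Poisson law of mean $\sigma t$ gives exponentially small mass to the integers $n$ with $n+1\notin[n_k,2n_k]$, so their relative weight tends to $0$.
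Thus the quotient is at most $\frac13+o(1)$ for even $k$, and at least $\frac23-o(1)$ for odd $k$.
As before, $h_t(x)/h_t(e)$ diverges for some $x$.

It remains to make the measure uniform.
Choose an integer $a$ such that $a\mu$ takes integer values, and an elementary abelian $2$-group $F$ of order at least $a$.
For each $x$ in the support of $\mu$ choose a subset $F_x$ of $F$ with $a\mu(x)$ elements, containing $0$, in such a way that $F_{x^{-1}}=F_x$.
The set $\{(x,y):y\in F_x\}$ is symmetric and contains the identity.
It generates $H\times F'$ for some subgroup $F'$ of $F$, and this group is finitely presented.
The uniform measure on the set projects to $\mu$.
If it had ratio limits, in discrete or in continuous time, then summing over $F'$ would give ratio limits for $\mu$.
We have shown that these do not exist.
\end{proof}

\end{document}
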